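\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newfont{\cyr}{wncyr10}
\newcommand{\sha}{{\mbox{\cyr Sh}}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bV}{{\mathbf V}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\ov}[1]{{\overline{#1}}}
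\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ob}{ob}

\begin{document}
\title[Birch and Swinnerton-Dyer at non-split primes]{On the $p$-adic Birch
and Swinnerton-Dyer conjecture for CM elliptic curves\\ at non-split primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve with complex multiplication by an imaginary
quadratic field $K$ of class number one. When $p$ does not split in $K$, the
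Bernoulli--Hurwitz numbers of $E$ are interpolated by an unbounded $p$-adic
$L$-function, which goes back to Katz, Boxall, and Schneider and Teitelbaum.

We relate the order of vanishing of this function at $s=1$ to the
Mordell--Weil rank and to a canonical $p$-adic height. For self-dual twists
of analytic rank one we prove that the zero is simple, at every inert or
ramified prime and for every type of reduction. For curves over $\bQ$ and
good inert primes $p\ge5$, we determine the leading coefficient up to a unit
in all ranks, and up to sign in analytic rank one.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

This article develops the $\fp$-adic Birch and Swinnerton-Dyer theory of
elliptic curves with complex multiplication at the primes that do not split
in the CM field.

Let $K$ be an imaginary quadratic field of class number one, let $E/K$ be an
elliptic curve with complex multiplication by $O_K$, and let $\psi$ be its
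Grossencharacter. At a good split prime $p=\fp\fp^*$, the Katz two-variable
$p$-adic $L$-function restricts, along the powers of $\psi$, to a function
$L_\fp(s)$ that interpolates the values $L(\ov\psi^k,k)$. Its behaviour at
$s=1$ is the subject of a conjecture of Bernardi, Goldstein and Stephens
\cite{BGS}. The work of Perrin-Riou \cite{PR1,PR2}, Rubin \cite{R2} and
Bertrand \cite{Bt} gives the leading coefficient up to a unit when the
height is non-degenerate and $\sha[p^\infty]$ is finite, and it gives a
simple zero and an exact formula for curves over $\bQ$ of analytic rank one.
Rubin \cite{R1} found a variant of the conjecture at the conjugate character
$\psi^*$ and compared it with the original. Agboola \cite{A1,A2} showed that
this variant is governed by a Selmer group with altered local conditions at
$p$, and he expressed the derivative in rank zero by a height on that group.

Suppose from now on that there is only one prime $\fp$ of $K$ above $p$.
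There is then no Katz measure. The values $L(\ov\psi^k,k)$ can still be
interpolated, by work of Katz \cite{Kz}, Boxall \cite{Bo}, and Schneider and
Teitelbaum \cite{ST} (see also \cite{BaK,KS}), but the interpolating
function does not come from the Iwasawa algebra. As far as we know, no
arithmetic interpretation of its derivatives at $s=1$ has been given. Formulae
in positive rank at such primes are known for other $p$-adic $L$-functions:
for the cyclotomic ones at good primes \cite{BPR,Ko}, and for anticyclotomic
ones, whose values give logarithms of points \cite{BKO,FW}. For recent main
conjectures at bad or ramified primes, see \cite{BKNO,FL}.

We allow all finite order twists. Let $\vp$ be a Hecke character of $K$ with
$\vp((a))=a$ for all $a$ congruent to $1$ modulo some ideal. Replacing $E$
by a twist, we may suppose that $E$ has good reduction at $\fp$
\cite[\S5]{R3}. Then $\vp=\psi\chi$, where $\chi$ has finite order and
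may be ramified at $\fp$. Put $\vp_k:=\vp\psi^{k-1}$ and
$q:=\mathbf N\fp$. Let $\ff$ be the prime-to-$\fp$ part of the least common
multiple of the conductors of $\psi$ and $\chi$, and let $\Omega_\infty$
generate the period lattice of $E$. The function in question is analytic
near $s=1$ and satisfies
\begin{equation}\label{E:interpolate}
L_\fp(\vp,k)=c\,b^k\,(k-1)!\,\Bigl(1-\frac{\vp_k(\fp)}{q}\Bigr)
\frac{L_\ff(\ov{\vp}_k,k)}{\Omega_\infty^k}
\end{equation}
for all positive integers $k\equiv1\pmod{q-1}$ that are $p$-adically close
to $1$. Here $b,c\in\bC_p^\times$ do not depend on $k$, and
$\vp_k(\fp)=0$ if $\vp$ is ramified at $\fp$.

Let $K_\chi/K$ be the extension cut out by $\chi$, and write $r(\vp)$ for
the multiplicity of $\chi^{-1}$ in $E(K_\chi)\otimes_{O_K}\bC$. Let
$r_\fp(\vp)$ be the dimension of the Bloch--Kato Selmer group of the $p$-adic
character attached to $\vp$. Thus $r_\fp(\vp)=r(\vp)$ exactly when the
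corresponding part of $\sha(E/K_\chi)[p^\infty]$ is finite. In Section
\ref{S:height} we define a height pairing $H$ between two eigenspaces of
dimension $r(\vp)$ in the Mordell--Weil group. It is a component of the
$p$-adic logarithm on a semi-abelian variety, and it needs no splitting of
the Hodge filtration.

\begin{Thm}\label{T:A}
For every $\vp$ and every non-split prime $\fp$, we have
\[
\ord_{s=1}L_\fp(\vp,s)\ \ge\ r_\fp(\vp)\ \ge\ r(\vp).
\]
The order of vanishing is equal to $r(\vp)$ if and only if
$r_\fp(\vp)=r(\vp)$ and $H$ is non-degenerate.
\end{Thm}

\begin{Thm}\label{T:B}
(a) If $r(\vp)=1$, then $H$ is non-degenerate.

(b) Suppose that $\vp(\ov\fa)=\ov{\vp(\fa)}$ for all $\fa$, and that
$\ord_{s=1}L(\vp,s)\le1$. Then
\[
\ord_{s=1}L_\fp(\vp,s)=\ord_{s=1}L(\vp,s)=r(\vp).
\]
\end{Thm}

Theorem \ref{T:B} includes characters whose theta series is supercuspidal at
$p$, so that the construction of the cyclotomic $p$-adic $L$-function from a
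non-zero $U_p$-eigenvalue is unavailable. It applies, for instance, to the
congruent number curves at $p=2$ and to the curves $x^3+y^3=n$ at $p=3$. By
a theorem of Rohrlich \cite{Ro1}, the hypotheses of (b) hold for all but
finitely many anticyclotomic twists of $p$-power conductor of any CM curve
over $\bQ$.

For our third result, suppose that $E$ is defined over $\bQ$, that
$\vp=\psi$, and that $p\ge5$ is inert in $K$ and of good reduction. We call
this \emph{the good case}. Let $\Omega_E$ be the real N\'eron period. We
rescale $L_\fp(\psi,s)$ to a function $L_p(E,s)$ such that
\begin{equation}\label{E:good}
L_p(E,k)=\Omega_p^{1-k}\,(k-1)!\,\bigl(1-(-p)^{k-2}\bigr)
\frac{L(\ov\psi^k,k)}{\Omega_E^k},
\end{equation}
where $\Omega_p\in\bC_p^\times$ is a period. Let $\Reg_p(E)$ be the
determinant of $H$ on a basis of $E(\bQ)$ modulo torsion (see Remark
\ref{R:theta}). Fix $\alpha$ with $\alpha^2=-p$, and write $L_\alpha(E,s)$
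and $\Reg_\alpha(E)$ for the cyclotomic $p$-adic $L$-function and regulator
attached to $\alpha$. We normalise the cyclotomic height and the
N\'eron--Tate height $\hat h$ as in the respective conjectures of Birch and
Swinnerton-Dyer.

\begin{Thm}\label{T:C}
Suppose that we are in the good case, and let $r$ be the rank of $E(\bQ)$.
There is a number $\fS\in K_\fp$ with the following properties.

(a) If $\sha(E/\bQ)[p^\infty]$ is finite, then $\fS$ is a unit multiple of
its order; otherwise $\fS=0$.

(b) We have
\begin{align*}
\lim_{s\to1}\frac{L_p(E,s)}{(s-1)^r}
&=\pm\Bigl(1+\frac1p\Bigr)\cdot\fS\cdot\Reg_p(E),\\
\lim_{s\to1}\frac{L_\alpha(E,s)}{(s-1)^r}
&=\pm\Bigl(1-\frac1\alpha\Bigr)^2\cdot\fS\cdot\Reg_\alpha(E).
\end{align*}

(c) If $\ord_{s=1}L(E,s)=1$ and $P\in E(\bQ)$ has infinite order, then
$H(P,P)\ne0$ and
\[
\frac{L_p'(E,1)}{H(P,P)}
=\pm\Bigl(1+\frac1p\Bigr)\frac{L'(E,1)}{\Omega_E\,\hat h(P)}.
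\]
\end{Thm}

The natural conjecture for $L_p(E,s)$ is therefore that $\Reg_p(E)\neq0$ and
that $\pm\fS=\#\sha(E/\bQ)\prod_\ell c_\ell/\#E(\bQ)_{\mathrm{tors}}^2$. When
both regulators are non-zero, (b) shows that this is equivalent, up to sign,
to the cyclotomic conjecture. This is the counterpart of Rubin's comparison
in the split case. Part (c) is a formula of Gross--Zagier type for the
Bernoulli--Hurwitz numbers.

The proofs run as follows. At a non-split prime the local units have rank
two over the Iwasawa algebra, and $L_\fp(\vp,s)$ is obtained by applying to
the elliptic units a linear form that exists only along one analytic arc of
characters. We treat this linear form as a local condition at $\fp$, in the
spirit of \cite{A1}. The main conjecture then expresses the leading
coefficient through a Bockstein pairing; this step follows a familiar pattern
(cf. \cite[\S11]{N}, \cite{BKS}). The main point is to compute that pairing.
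We show that the local condition remains de Rham, to first order, at the
non-identity embedding of $K_\fp$, and that this property forces the
Bockstein pairing to be $\pm H$. Such local classes are the analytic classes
of Lubin--Tate theory \cite{BF}; they are used to define Selmer groups in
\cite{Ma}. Finally, $H$ is a linear form in $p$-adic logarithms with
algebraic coefficients. We prove that it does not vanish by transcendence
theory, as Bertrand did for points on $E$ itself \cite{Bt} (see also
\cite{BSW}).

Sections \ref{S:formal} and \ref{S:elliptic} contain the construction of the
local condition and of the $L$-function. The Bockstein pairing is introduced
in Section \ref{S:selmer} and is identified with $H$ in Section
\ref{S:height}. Section \ref{S:nonvanish} contains the transcendence
argument, and the three theorems are deduced in Section \ref{S:proofs}.

We should say what is not proved here. We do not show that $H$ is
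non-degenerate, or that $\sha[p^\infty]$ is finite, in rank greater than one.
We do not compute the leading coefficient outside the good case, and we have
not determined the signs in Theorem \ref{T:C}.
\medskip

\noindent{\bf Notation and conventions.} We fix embeddings of $\ov K$ into
$\bC$ and $\bC_p$. Put $F:=K_\fp$, let $\cO$ be its ring of integers, and
let $\tau$ be the non-trivial automorphism of $F/\bQ_p$. We write
$\sigma_\fa$ for the arithmetic Artin symbol, and we view $\chi$ as a Galois
character by $\chi(\sigma_\fa)=\chi(\fa)$. Let $T$ be the $p$-adic Tate
module of $E$, and $\kappa:G_K\to\cO^\times$ the character giving the action
on $T$. Set
\[
\pi:=\psi(\fp),\qquad \rho:=\kappa\chi,\qquad \lambda:=\log_p\circ\,\kappa .
\]
We fix a differential $\omega$ on $E$ that is minimal at $\fp$ and has period
lattice $\Omega_\infty O_K$, and we write $\partial$ for the dual
derivation. In the good case $\omega$ is the N\'eron differential over
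$\bQ$, and $\pi=-p$.

Put $K_n:=K(E[\ff\fp^n])$, which is the ray class field modulo $\ff\fp^n$,
and $G_n:=\Gal(K_n/K)$. Then
\[
G:=\varprojlim G_n=\Delta\times\cO^\times ,
\]
where $\Delta\simeq G_0$ is the kernel of $\kappa$ and $\cO^\times$ is the
inertia group at $\fp$. Let $\Fr\in\Delta$ be the Frobenius of $\fp$. We
write $S$ for the set of primes dividing $\ff\fp$, and $G_S$ for the Galois
group of the maximal extension of $K$ unramified outside $S$.

Let $L\subset\bC_p$ be a sufficiently large finite extension of $F$. Put
$V:=L(\rho)$ and $V':=\Hom_L(V,L(1))$, and write $\Sel(V)$ and $\Sel(V')$
for their Bloch--Kato Selmer groups over $K$. Let $\Lambda$ be the
localisation of $O_L[[G]]$ at the kernel of $\rho$; it is a regular local
ring with residue field $L$. Let $\bV$ be $\Lambda$ with the tautological
Galois action, and put $\bV':=\Hom_\Lambda(\bV,\Lambda(1))$. We write
$R:=L\{\ve\}$ for the ring of germs of analytic functions at $\ve=0$.

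For an $L$-linear representation $W$ of $G_F$ we have
\[
B_\dR\otimes_{\bQ_p}W=(B_\dR\otimes_{F}W)\oplus(B_\dR\otimes_{F,\tau}W).
\]
This splits the tangent space $t(W):=D_\dR(W)/\mathrm{Fil}^0$ as
$t(W)_\id\oplus t(W)_\tau$. We call $W$ \emph{$\tau$-de Rham} if
$B_\dR\otimes_{F,\tau}W$ has a basis of invariant vectors. This property
passes to subquotients and to tensor products over $L$, and
$D_\dR(-)_\tau$ is exact on such representations. The Hodge--Tate weights of
$\kappa$ are $1$ at $\id$ and $0$ at $\tau$, so that
\begin{equation}\label{E:tangent}
t(V)=t(V)_\id,\qquad t(V')=t(V')_\tau .
\end{equation}

\section{Formal groups and distributions}\label{S:formal}

In this section we construct an analytic family of linear forms on the local
units, and we interpret it in Galois cohomology.

The formal group $\hat E$ over $\cO$ is a Lubin--Tate group with parameter
$\pi$. Fix a generator $w=(w_n)$ of $T$ with $\pi w_{n+1}=w_n$. Let $U$ be
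the inverse limit, under the norm maps, of the $p$-completions of
$(O_{K_n}\otimes\bZ_p)^\times$, and let $F_n$ be the closure of $K_n$ in
$\bC_p$. Coleman \cite{Co} attaches to each $u\in U$ a power series
$g_u\in O_{F_0}[[Z]]^\times$ with $g_u(w_n)=\Fr^n(u_n)$ in $F_n$ for all
$n\ge1$. It satisfies
\begin{equation}\label{E:coleman}
g_{au}=g_u\circ[a]\quad(a\in\cO^\times),\qquad
\prod_{\xi\in E[\fp]}g_u(Z\oplus\xi)=g_{\Fr u}([\pi]Z).
\end{equation}

We next recall the Fourier theory of \cite[\S\S2--3]{ST}. The points $Z$ of
the open unit disc parametrise the locally $F$-analytic characters $e_Z$ of
$\cO$, compatibly with the $\cO$-module structures. The transform
$\mu\mapsto\int e_Z\,d\mu$ is a topological isomorphism from the locally
$F$-analytic $\bC_p$-valued distributions on $\cO$ to the rigid functions on
the disc. There is a period $\Omega_\pi\in\bC_p^\times$ such that $\partial$
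corresponds to multiplication by $\Omega_\pi x$.

Let $\mu_u$ be the distribution whose transform is $\log g_u$. For small
$\ve$, put $\rho_\ve:=\rho\cdot\exp(\ve\lambda)$ and
\[
\cL_u(\ve):=\sum_{\sigma\in\Delta}\chi(\sigma)^{-1}
\int_{\cO^\times}\rho_\ve(x)\,d\mu_{\sigma u}(x).
\]
The map $u\mapsto\cL_u$ is a continuous homomorphism from $U$ to the
analytic functions on a fixed small disc. By \eqref{E:coleman} we have
$\cL_{gu}=\rho_\ve(g)\cL_u$ for all $g\in G$. Hence $\cL$ extends to a
$\Lambda$-linear map
\[
\cL:U\otimes_{\bZ_p[[G]]}\Lambda\longrightarrow\bC_p\{\ve\},
\]
where $\Lambda$ acts on the target through $\rho_\ve$.

Let $\cK$ be the set of positive integers $k\equiv1\pmod{(q-1)p^j}$, where
$j$ is large. For $k\in\cK$ we have $k\ne2$ and
$\rho_{k-1}=\kappa^k\chi$. Let $n\ge1$ be minimal such that $\chi$ factors
through $G_n$, and set
\[
D_k(u):=\sum_{\sigma\in\Delta}\ \sum_{a\in(\cO/\fp^n)^\times}
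\chi(\sigma a)^{-1}\,(\partial^k\log g_{\sigma u})([a]w_n).
\]

\begin{lemma}\label{L:moments}
For $k\in\cK$ we have $\cL_u(k-1)=\Omega_\pi^{-k}c_kD_k(u)$ with $c_k\ne0$.
If $\chi$ is ramified at $\fp$, then $c_k$ does not depend on $k$. Otherwise
\[
c_k=\frac{1-\vp_k(\fp)/q}{\vp_k(\fp)-1}.
\]
\end{lemma}

\begin{proof}
We have $(\partial^k\log g_u)([a]w_n)=\Omega_\pi^k\int x^ke_{w_n}(ax)\,
d\mu_u$, and $e_{w_n}$ is a primitive character of $\cO/\fp^n$. If $\chi$ is
ramified at $\fp$, then $\sum_a\chi(a)^{-1}e_{w_n}(ax)$ vanishes for
$x\in\fp$, and for $x\in\cO^\times$ it is $\chi(x)$ times a non-zero Gauss
sum. This proves the first case.

Suppose that $\chi$ is unramified at $\fp$, so that $n=1$. For
$X\subseteq\cO$ put
$m(X):=\sum_\sigma\chi(\sigma)^{-1}\int_Xx^k\,d\mu_{\sigma u}$. The function
$\sum_{\xi\in E[\fp]}e_\xi$ is $q$ times the characteristic function of
$\fp$. So the second relation in \eqref{E:coleman} gives
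$q\,m(\fp)=\vp_k(\fp)\,m(\cO)$. Hence
\[
D_k(u)=\Omega_\pi^k(\vp_k(\fp)-1)\,m(\cO),\qquad
\cL_u(k-1)=(1-\vp_k(\fp)/q)\,m(\cO).
\]
Neither factor vanishes, because $|\vp_k(\fp)|=q^{k/2}$ and $k\ne2$.
\end{proof}

Neither $V$ nor $V'$ has non-zero $G_F$-invariants. The perfect complex
$R\Gamma(F,\bV)$ is therefore concentrated in degree one, and
\[
N:=H^1(F,\bV)
\]
is free of rank two over $\Lambda$ and commutes with base change. Shapiro's
lemma and Kummer theory give $H^1(F,\bV')=U\otimes\Lambda$. (The valuations
contribute nothing, since $\cO^\times$ acts trivially on them and
non-trivially on $V$.) Local duality now gives a perfect pairing
$\langle\,,\,\rangle:N\times(U\otimes\Lambda)\to\Lambda$.

We shall use Kato's explicit reciprocity law \cite[Chapter II, Theorem
2.1.7]{K1}, which for $k=1$ is that of Wiles. It states that for $m,k\ge1$,
the image $u_{m,k}$ of $u\otimes w^{\otimes-k}$ in
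$H^1(F_m,T^{\otimes-k}(1))$ satisfies
\begin{equation}\label{E:kato}
\exp^*(u_{m,k})=\pm\frac{\pi^{-mk}}{(k-1)!}\,
(\partial^k\log g_{\Fr^{-m}u})(w_m)\cdot\omega^{\otimes k}.
\end{equation}
Tensor powers are taken over $\cO$, and the sign does not depend on $u$ or
$m$.

Write $L[\ve]:=R/\ve^2R$, and let $V_\ve$ be $L[\ve]$ with Galois action
given by $\rho\cdot(1+\ve\lambda)$.

\begin{proposition}\label{P:local}
There are a unit $a(\ve)\in\bC_p\{\ve\}$ and a class
$x_\ve\in N\otimes_\Lambda R$ such that
$\cL_u(\ve)=a(\ve)\langle x_\ve,u\rangle$ for all $u$, and such that:

(a) the specialisation $x_0$ spans $H^1_f(F,V)$;

(b) the extension $0\to V_\ve\to X\to L[\ve]\to0$ defined by $x_\ve$ modulo
$\ve^2$ is $\tau$-de Rham.
\end{proposition}

\begin{proof}
Let $k\in\cK$ and $V_k:=L(\kappa^k\chi)$. The space $t(V_k)$ is a line, and
since $k\ne0,2$, the Bloch--Kato exponential maps it isomorphically onto
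$H^1_f(F,V_k)$. The dual exponential commutes with corestriction. So
\eqref{E:kato} shows that $D_k(u)$ is a non-zero constant times the dual
exponential of the image of $u$ in $H^1(F,\Hom_L(V_k,L(1)))$. By Lemma
\ref{L:moments}, it follows that
\begin{equation}\label{E:line}
u\mapsto\cL_u(k-1)\quad\text{is a generator of}\quad
H^1_f(F,V_k)\otimes_L\bC_p .
\end{equation}

Choose a basis $b_1,b_2$ of $N$, and write $\cL=a_1b_1+a_2b_2$ with
$a_i\in\bC_p\{\ve\}$. By \eqref{E:line} with $k=1$, we may assume that
$a_1(0)\ne0$. By \eqref{E:line} again, $a_2/a_1$ takes values in $L$ at the
points $\ve=k-1$ near $0$. These points lie in $\bZ_p$ and accumulate at $0$,
so the Taylor coefficients of $a_2/a_1$ lie in $L$. We set $a:=a_1$ and
$x_\ve:=b_1+(a_2/a_1)b_2$. Then (a) holds.

Over a small closed disc, $x_\ve$ defines a family of two-dimensional
representations of $G_F$, which is an extension of the trivial character by
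$\rho_\ve$. Its fibre at $\ve=k-1$ is de Rham by \eqref{E:line}, and both of
its Hodge--Tate weights at $\tau$ are zero. The $\tau$-component of the Sen
operator therefore vanishes on this fibre. The Sen operator of a family
commutes with specialisation \cite[\S4.1]{BC}, and the points $k-1$ are
Zariski dense in the disc. So the $\tau$-component vanishes identically, and
in particular it vanishes on $X$. Thus $\bC_p\otimes_{F,\tau}X$ has a basis
of invariant vectors. Since $H^1(F,\bC_p(i))=0$ for $i>0$, this basis lifts
to an invariant basis of $B^+_\dR\otimes_{F,\tau}X$. This proves (b).
\end{proof}

\section{Elliptic units and the $p$-adic $L$-function}\label{S:elliptic}

We now apply $\cL$ to elliptic units. For $\chi=1$ this is the construction
of \cite[\S5]{ST}. The facts that we need about elliptic units can be found
in \cite[\S7]{R3}.

Write $\ff=(f)$; this ideal is not $(1)$. Let $\xi_m\in E[\ff\fp^m]$ be the
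point corresponding to $\Omega_\infty/(f\pi^m)$, and from now on take $w_m$
to be its $\fp$-primary component. Then $\xi_0+w_m=\Fr^m\xi_m$. Choose an
ideal $\fa\ne(1)$ prime to $6\ff\fp$. In the good case we also require that
$\psi(\fa)\not\equiv1\pmod p$. Let $\Theta\in K(E)$ be the standard function
with divisor $12(\mathbf N\fa\,(0)-E[\fa])$.

The units $\Theta(\xi_m)$, for $m\ge1$, form a norm-coherent sequence $e$.
Its Coleman series is $\Theta(\xi_0\oplus Z)$, up to a root of unity. The
expression of $\partial^k\log\Theta$ by Eisenstein series gives
\begin{multline}\label{E:eis}
\sum_{\sigma\in G_m}\chi(\sigma)^{-1}(\partial^k\log\Theta)(\sigma\xi_m)\\
=12(-1)^{k-1}(k-1)!\,(\mathbf N\fa-\vp_k(\fa))\,(f\pi^m)^k\,
\frac{L_{\ff\fp}(\ov{\vp}_k,k)}{\Omega_\infty^k}
\end{multline}
for every $k,m\ge1$ and every character $\chi$ of $G_m$.

Since $|\vp(\fa)|=\mathbf N\fa^{1/2}$, the element
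$12(\mathbf N\fa-\sigma_\fa)$ is a unit of $\Lambda$. We put
\[
z:=\bigl(12(\mathbf N\fa-\sigma_\fa)\bigr)^{-1}e\in H^1(G_S,\bV'),\qquad
L_\fp(\vp,s):=\cL_z(s-1).
\]
The sum $D_k(e)$ is $\chi(\Fr)^n$ times the left side of \eqref{E:eis} with
$m=n$. So Lemma \ref{L:moments} gives \eqref{E:interpolate}. If $\chi$ is
ramified at $\fp$, then $b=-f\pi^n/\Omega_\pi$. If it is not, then
$L_{\ff\fp}(\ov\vp_k,k)=(1-\vp_k(\fp)^{-1})L_\ff(\ov\vp_k,k)$, and we find
that $b=-f/\Omega_\pi$ and $c=-1$.

In the good case we set
\begin{equation}\label{E:normal}
z_E:=\frac{\Omega_\infty}{f\,\Omega_E}\,z,\qquad
L_p(E,s):=\Omega_\pi\,\cL_{z_E}(s-1).
\end{equation}
This gives \eqref{E:good} with
$\Omega_p=\Omega_\pi\Omega_\infty/(f\Omega_E)$. Either $\Omega_E$ or
$\Omega_E/2$ is a primitive vector of the period lattice. As $p$ is odd and
inert, it follows that $\Omega_\infty/(f\Omega_E)\in\cO^\times$.

We also need an integral version of $\Lambda$ in the good case. Let
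$\Lambda_0$ be the quotient of $\cO[[G]]$ on which the torsion subgroup of
$G$ acts through $\kappa$. It is a power series ring in two variables over
$\cO$, and for $L=F$ the ring $\Lambda$ is one of its localisations. By our
choice of $\fa$, the class $z$ is defined over $\Lambda_0$.

The following is the two-variable main conjecture of Rubin \cite{R2}, in the
form proved for all primes by Johnson-Leung and Kings. See
\cite[Theorem 5.2]{JK}, and \cite[Theorem 2.1]{BT} for the statement after
inverting $p$.

\begin{theorem}\label{T:mc}
The $\Lambda$-modules $H^2(G_S,\bV')$ and $H^1(G_S,\bV')/\Lambda z$ are
torsion, and they have the same characteristic ideal. In the good case the
same is true over $\Lambda_0$.\qed
\end{theorem}

\section{Selmer groups and leading terms}\label{S:selmer}

In this section we express the leading term of $\langle x_\ve,z\rangle$ as a
determinant. We allow more general arcs and local conditions, so that the
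result also applies to cyclotomic $L$-functions.

For $v\in S$ with $v\ne\fp$, the complex $R\Gamma(K_v,\bV)$ is acyclic,
because $V$ and $V'$ have no non-zero $G_{K_v}$-invariants. By the global
Euler characteristic formula, $R\Gamma(G_S,\bV)$ is represented by a complex
$\Lambda^{d+1}\to\Lambda^d$ in degrees $1$ and $2$. Cohomology with compact
support is therefore computed by a complex
\[
\Phi:\Lambda^{d+1}\longrightarrow\Lambda^d\oplus N
\]
in the same degrees, whose second component induces localisation at $\fp$.
Poitou--Tate duality \cite[\S5]{N} gives
\begin{equation}\label{E:PT}
H^1(G_S,\bV')=\Hom_\Lambda(\Coker\Phi,\Lambda),\qquad
H^2(G_S,\bV')=\Coker({}^t\Phi).
\end{equation}
A class in $H^1(G_S,\bV')$, viewed in this way as a linear form, restricts on
$N$ to the local pairing (up to a sign, which we absorb into
\eqref{E:PT}). These descriptions are compatible with base change of the
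complexes.

In the good case all of this also holds over $\Lambda_0$. Indeed, for every
$v\in S$ the inertia group at $v$ has no non-zero fixed vector in $E[p]$. For
$v\mid\ff$ this is because it acts through a non-trivial subgroup of
$O_K^\times$, and $O_K^\times$ injects into $(\cO/p)^\times$.

\begin{lemma}\label{L:cramer}
The linear form $z$ on $\Lambda^d\oplus N$ is a unit multiple of
$y\mapsto\det(\Phi\,|\,y)$. In the good case the same is true over
$\Lambda_0$.
\end{lemma}

\begin{proof}
By Theorem \ref{T:mc}, $\Phi$ has rank $d+1$. The form
$\det(\Phi\,|\,\cdot)$ kills the image of $\Phi$, and its coordinates are the
maximal minors of $\Phi$. Let $g$ be their greatest common divisor. Then $g$
generates the characteristic ideal of $\Coker({}^t\Phi)$. Since our ring is
factorial, $\Hom(\Coker\Phi,\Lambda)$ is freely generated by
$g^{-1}\det(\Phi\,|\,\cdot)$. The lemma now follows from \eqref{E:PT} and
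Theorem \ref{T:mc}.
\end{proof}

By an \emph{arc} we mean a pair $(\lambda_1,x_\ve)$ of the following kind.
First, $\lambda_1:G\to F$ is a continuous homomorphism, which makes $R$ a
$\Lambda$-algebra through $\rho\cdot\exp(\ve\lambda_1)$. Second,
$x_\ve\in N\otimes_\Lambda R$ is a class such that $x_0$ spans $H^1_f(F,V)$.
The pair $(\lambda,x_\ve)$ of Proposition \ref{P:local} will be called the
\emph{Lubin--Tate arc}.

An arc determines a square matrix
\[
\Psi(\ve):=(\Phi\,|\,{-x_\ve}):R^{d+1}\oplus R\longrightarrow
R^d\oplus(N\otimes R).
\]
The kernel of $\Psi(0)$ is $\Sel(V)$. By \eqref{E:PT}, the dual of its
cokernel consists of the classes in $H^1(G_S,V')$ that are orthogonal to
$x_0$, and so it is $\Sel(V')$. Both spaces therefore have dimension
$r_\fp:=r_\fp(\vp)$. The derivative $\Psi'(0)$ induces the Bockstein map
$\beta:\Ker\Psi(0)\to\Coker\Psi(0)$, and we define
\[
h:\Sel(V)\times\Sel(V')\to L,\qquad h(P,Q):=Q(\beta(P)).
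\]
This pairing does not change if $x_\ve$ is multiplied by a unit of $R$.

\begin{proposition}\label{P:leading}
Fix a generator $x_0$ of $H^1_f(F,V)$, and bases of $\Sel(V)$ and $\Sel(V')$.

(a) There is a constant $\gamma\in L^\times$ such that for every arc with
this $x_0$,
\[
\langle x_\ve,z\rangle=\gamma\cdot\det(h)\cdot\ve^{r_\fp}
+O(\ve^{r_\fp+1}).
\]

(b) Suppose that $P\in\Sel(V)$ and that $\loc_\fp P=c\,x_0$ with $c\ne0$.
Then the specialisation $z_0$ of $z$ lies in $\Sel(V')$, and
\[
c\,\langle x_\ve,z\rangle=-h(P,z_0)\,\ve+O(\ve^2).
\]

(c) Suppose that we are in the good case and that $\sha(E/K)[p^\infty]$ is
finite. Put $T':=\Hom_\cO(T,\cO(1))$. If $x_0$ generates $H^1_f(F,T)$, and if
the bases are $\cO$-bases of the compact Selmer groups of $T$ and $T'$, then
$\gamma$ generates the Fitting ideal of $\sha(E/K)[p^\infty]$ over $\cO$.
\end{proposition}

\begin{proof}
(a) By Lemma \ref{L:cramer}, $\langle x_\ve,z\rangle$ is $\det\Psi(\ve)$
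times the image of a fixed unit of $\Lambda$. Change bases over $L$ so that
$\Psi(0)$ is block diagonal, with an invertible block $\Psi_1$ and a zero
block of size $r_\fp$. Then
$\det\Psi(\ve)=\det(\Psi_1)\det(\beta)\ve^{r_\fp}+O(\ve^{r_\fp+1})$. The
matrix $\Psi(0)$ depends only on $x_0$, and (a) follows.

(b) Lift $P$ to a constant vector $\tilde P\in R^{d+1}$. Then
$\Phi(\tilde P)-c\,x_\ve=\ve y$, where $y(0)$ represents $\beta(P)$. Now apply
the linear form $z$, which kills $\Phi(\tilde P)$.

(c) Here $\Psi(0)$ has entries in $\cO$, and the unit of Lemma
\ref{L:cramer} lies in $\Lambda_0^\times$. If we put $\Psi(0)$ in Smith
normal form, the proof of (a) shows that $\gamma$ generates the Fitting ideal
of the torsion submodule of $\Coker\Psi(0)$. This submodule is the quotient
of $\Ker(\Psi(0)\otimes F/\cO)$ by its maximal divisible subgroup. The class
$x_0$ is primitive in $H^1(F,T)$, and $x_0\otimes F/\cO$ is the Kummer image
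of $E(F)\otimes\bQ_p/\bZ_p$. Hence $\Ker(\Psi(0)\otimes F/\cO)$ is the
$p^\infty$-Selmer group of $E/K$, and the quotient is $\sha(E/K)[p^\infty]$.
\end{proof}

\section{The $p$-adic height pairing}\label{S:height}

We now define the pairing $H$, and we show that it is the Bockstein pairing
of the Lubin--Tate arc.

Let $A:=\Res_{K_\chi/K}E$, and identify $A$ with its dual. It has good
reduction outside $S$, and $O_K$ acts on $\Lie A$ by scalars. The
representation $V_pA\otimes_{\bQ_p}L$ is a sum of distinct characters, which
are the eigenspaces for the algebra $O_K[\Gal(K_\chi/K)]$. We identify $V$
with one summand and, by the Weil pairing, $V'$ with another. Let
\[
M,\ M'\subseteq A(K)\otimes_\bZ L
\]
be the corresponding eigenspaces. An element $a\in O_K$ acts on $M$ by $a$
and on $M'$ by $\ov a$. Both spaces have bases with algebraic coordinates,
and complex conjugation of these coordinates exchanges them. Both have
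dimension $r(\vp)$, and the Kummer map embeds them in $\Sel(V)$ and
$\Sel(V')$.

Let $\mathcal A/O_K$ be the N\'eron model of $A$. Choose points
$P_1,\dots,P_m\in\mathcal A^0(O_K)$ that form a basis of $A(K)\otimes\bQ$.
They define an extension of group schemes over $O_K$ (see \cite{Bl,MT})
\[
0\to\bG_{\mathrm m}^m\to\cG\to\mathcal A\to0 .
\]
Since $O_K$ has trivial class group and finite unit group, the map
$\cG(O_K)\otimes\bQ\to A(K)\otimes\bQ$ is bijective. Write $Q\mapsto\tilde Q$
for its inverse. The $p$-adic logarithm of $\cG$ gives an $L$-linear map
\[
A(K)\otimes L\to\Lie\cG_K\otimes_KL,\qquad Q\mapsto\log\tilde Q .
\]
For $Q\in M'$ and $a\in O_K$ we have $a\log Q=\log([a]Q)=\ov a\log Q$ in
$\Lie A\otimes_KL$. Hence $\log Q=0$, and so $\log\tilde Q$ lies in
$\Lie(\bG_{\mathrm m}^m)\otimes L=L^m$.

\begin{definition}\label{D:height}
For $P=\sum_ia_iP_i\in M$ and $Q\in M'$, we set
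\[
H(P,Q):=\sum_ia_i\,(\log\tilde Q)_i\in L .
\]
\end{definition}

\begin{theorem}\label{T:compare}
Let $h$ be the pairing attached to the Lubin--Tate arc. Then $h=\pm H$ on
$M\times M'$.
\end{theorem}

We first isolate the local part of the argument. Let $x:G_S\to V$ be a
cocycle. It defines an extension $Y=L(1)\oplus V'$ of $V'$ by $L(1)$, with
action
\[
g(a,b)=\bigl(ga+x(g)\otimes gb,\ gb\bigr),
\]
where we identify $V\otimes V'$ with $L(1)$. A $1$-cochain $(c,y)$ with values
in $Y$ is a cocycle if and only if $dy=0$ and $dc=-x\cup y$.

Let $v\in S$, and suppose that $x+\ve x_v'$ is a cocycle of $G_{K_v}$ with
values in $V_\ve$. This means that $dx_v'=-\lambda\cup x$. Let $X_v$ be the
corresponding extension of $L[\ve]$ by $V_\ve$. Let $Y_v$ be the inverse
image of $V'$ under the map $X_v\otimes_LV'\to L[\ve]\otimes_LV'$. There is
an exact sequence
\begin{equation}\label{E:Yv}
0\to\ve L(1)\to Y_v\to Y\to0 .
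\end{equation}
On lifting a cocycle $(c,y)$ to the cochain $(c+\ve\cdot0,y)$, we see that
the connecting map of \eqref{E:Yv}, followed by the invariant map, is
\[
\ob_v:H^1(K_v,Y)\to L,\qquad
(c,y)\mapsto\inv_v(\lambda\cup c+x_v'\cup y).
\]

\begin{lemma}\label{L:key}
Suppose that $x+\ve x_\fp'$ represents an $L$-multiple of the class $x_\ve$ of
Proposition \ref{P:local}. Then $t(Y)_\id=t(L(1))_\id=L$, and
\[
\ob_\fp(\exp_Y l)=\pm\,l_\id\qquad\text{for all }l\in t(Y).
\]
\end{lemma}

\begin{proof}
The representation $Y$ is de Rham at $\fp$ by Proposition \ref{P:local}(a),
and so the first assertion follows from \eqref{E:tangent}. We treat the two
components of $l$ separately.

By Proposition \ref{P:local}(b), $X_\fp$ is $\tau$-de Rham. Hence so is
$Y_\fp\subseteq X_\fp\otimes V'$, and the map
$D_\dR(Y_\fp)_\tau\to D_\dR(Y)_\tau$ is surjective. The Bloch--Kato
exponential is defined for all $p$-adic representations and is functorial. It
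follows that $\exp_Y(l_\tau)$ lifts to $H^1(F,Y_\fp)$, and so it is killed by
$\ob_\fp$.

The class $\exp_Y(l_\id)$ comes from $H^1(F,L(1))$, where $\ob_\fp$ is given
by cup product with $\lambda$. By Lubin--Tate theory,
$\inv_\fp(\lambda\cup u)=\pm\log_pu$ for $u\in\cO^\times$. The Kummer class of
$u$ is the exponential of $\log_pu\otimes1\in F\otimes_{\bQ_p}L=t(L(1))$. So
$\ob_\fp\circ\exp$ is, up to sign, the multiplication map
$F\otimes_{\bQ_p}L\to L$. This is the projection onto the $\id$-component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:compare}]
Let $P=\sum a_iP_i\in M$ and $Q\in M'$, and let $x$ represent the Kummer
class of $P$. Since $\loc_\fp P$ is a multiple of $x_0$, we may choose
$x'_\fp$ as in Lemma \ref{L:key}. For the other $v\in S$ we choose any $x_v'$
with $dx_v'=-\lambda\cup x$, which is possible because $H^2(K_v,V)=0$.

Let $W\subseteq V_p\cG\otimes L$ be the inverse image of $V'$. The extension
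class of $V_p\cG$ is given by the Kummer classes of the $P_i$, up to a
universal sign that we ignore. So the push-out of $W$ along
$(a_i):L(1)^m\to L(1)$ is $Y$. The quotient $(V_p\cG\otimes L)/W$ has no
non-zero invariants over $K$ or over any $K_v$, so $H^1(W)$ injects into
$H^1(V_p\cG\otimes L)$ both globally and locally. The Kummer class of
$\tilde Q$ lies in $H^1(G_S,W)$. Let $(c,y)$ represent its image in
$H^1(G_S,Y)$. Then $y$ represents the Kummer class of $Q$.

We compute $h(P,Q)$ with cochains. A class in $H^2_c(G_S,V)$ is given by a
global $2$-cocycle $\eta$ and local $1$-cochains $b_v$ with $db_v=\eta$ for
$v\in S$. If $\eta\cup y=d\theta$, then its Poitou--Tate pairing with $y$ is
$\pm\sum_v\inv_v(\theta-b_v\cup y)$. Regarded as a cochain with values in
$V_\ve$, the cocycle $x$ has coboundary $\ve\,\lambda\cup x$, and it differs
from the chosen local lifts by $-\ve x_v'$. Thus $\beta(P)$ is represented by
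$(\lambda\cup x,(-x_v')_v)$. Since $d(\lambda\cup c)=\lambda\cup x\cup y$, we
obtain
\[
h(P,Q)=\pm\sum_{v\in S}\inv_v(\lambda\cup c+x_v'\cup y)
=\pm\sum_{v\in S}\ob_v(c,y).
\]

If $v\ne\fp$, then the compact group $\cG(O_{K_v})$ has finite
$p$-completion. So the Kummer class of $\tilde Q$ vanishes at $v$, and
$\ob_v(c,y)=0$.

At $\fp$, the Kummer map of $\cG$ is the composite of the logarithm and the
Bloch--Kato exponential. This is \cite[Example 3.10.1]{BK}, applied over a
finite extension of $F$ over which $A$ has good reduction. The $\id$-component
of $t(V_p\cG\otimes L)=\Lie\cG_F\otimes_{\bQ_p}L$ is $\Lie\cG_K\otimes_KL$.
Hence the class of $(c,y)$ at $\fp$ is $\exp_Yl$ for some $l\in t(Y)$ with
$l_\id=H(P,Q)$. The theorem now follows from Lemma \ref{L:key}.
\end{proof}

\begin{remark}\label{R:theta}
In the good case $A=E$. Let $\delta$ be a square root of the discriminant of
$K$. For $P\in E(\bQ)$, put
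$P_\pm:=\frac12(P\otimes1\pm[\delta]P\otimes\delta^{-1})$, so that $P_+\in M$
and $P_-\in M'$. In Theorem \ref{T:C}, $H(P,Q)$ means $H(P_+,Q_-)$.

This pairing has an elementary description, which we shall not need. Let
$\vartheta$ be the sigma function of $E$, normalised so that
$\vartheta(az)^2/\vartheta(z)^{2\mathbf Na}$ is elliptic for $a\in O_K$. Let
$d(P)^2$ be the denominator of the $x$-coordinate of $P$. Bernardi's function
$\log_p(\vartheta(\log_\omega P)/d(P))$ is a quadratic form on a subgroup of
finite index in $E(K)$ \cite{Ber}. Let $B$ be the associated bilinear form,
so that $B(P,P)$ is twice this function. The usual coordinates on $\cG$ give
\[
H(P,Q)=\pm\tfrac12\bigl(B(P,Q)-\delta^{-1}B(P,[\delta]Q)\bigr),\qquad
H(P,P)=\pm\log_p\frac{\vartheta(\log_\omega P)}{d(P)} .
\]
\end{remark}

\section{Non-vanishing of heights}\label{S:nonvanish}

We use the $p$-adic analytic subgroup theorem in the following form
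\cite[Theorem 2.2]{FP}. Let $\mathcal J$ be a commutative algebraic group over
$\ov\bQ$, and let $\mathbf P\in\mathcal J(\ov\bQ)$ be a point at which the
$p$-adic logarithm is defined. Suppose that $\log\mathbf P$ is non-zero and
lies in $\mathfrak h\otimes\bC_p$ for a $\ov\bQ$-subspace $\mathfrak h$ of
$\Lie\mathcal J$. Then $\mathbf P$ lies in an algebraic subgroup of
$\mathcal J$ whose Lie algebra is contained in $\mathfrak h$.

Write $(\,,\,)_\infty$ for the $\bC$-bilinear extension of the N\'eron--Tate
pairing on $A(K)$.

\begin{proposition}\label{P:nonvanish}
Suppose that $P=\sum a_iP_i\in M$ and $Q=\sum b_jP_j\in M'$ have algebraic
coordinates. If $H(P,Q)=0$, then $(P,Q)_\infty=0$.
\end{proposition}

\begin{proof}
Lift each $P_j$ to $\tilde P_j\in\cG(O_K)$, and put
$\mathbf P:=(\tilde P_1,\dots,\tilde P_m)\in\cG^m(O_K)$. Extend the linear
form $(a_i)$ on $\Lie(\bG_{\mathrm m}^m)$ to a linear form $\ell$ on
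$\Lie\cG_{\ov\bQ}$. By hypothesis, the form $(X_j)\mapsto\sum_jb_j\ell(X_j)$
kills $\log\mathbf P$. So $\mathbf P$ lies in an algebraic subgroup
$\mathcal H$ of $\cG^m_{\ov\bQ}$ whose Lie algebra is killed by this form.

Let $\mathcal T=\bG_{\mathrm m}^{m^2}$ be the maximal torus of $\cG^m$. On
$\Lie\mathcal T$ our form is given by the matrix $(a_ib_j)$, and it vanishes
on $\Lie(\mathcal H\cap\mathcal T)$. Hence $(a_ib_j)$ is a $\ov\bQ$-linear
combination of integer matrices $\nu=(\nu_{ij})$ which, as characters of
$\mathcal T$, are trivial on $\mathcal H\cap\mathcal T$. It suffices to show
that $\sum\nu_{ij}(P_i,P_j)_\infty=0$ for each such $\nu$.

Let $\cG_\nu$ be the push-out of $\cG^m$ along $\nu$, which is an extension
of $A^m$ by $\bG_{\mathrm m}$. The image of $\mathcal H$ in $\cG_\nu$ meets
$\bG_{\mathrm m}$ trivially, and so it is proper. Thus the image of
$\mathbf P$ lies in a compact subgroup of $\cG_\nu(\bC)$.

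Let $|\cdot|_i:\cG(\bC)\to\mathbf R_{>0}$ be the unique continuous
homomorphism that extends the absolute value of the $i$-th coordinate of
$\bG_{\mathrm m}^m$. The homomorphism $(g_j)\mapsto\prod|g_j|_i^{\nu_{ij}}$
factors through $\cG_\nu(\bC)$, and so
$\sum\nu_{ij}\log|\tilde P_j|_i=0$. The points $\tilde P_j$ are integral, and
$K$ has only one infinite place. So Bloch's description of the N\'eron--Tate
pairing \cite{Bl} shows that $(P_i,P_j)_\infty$ is a fixed non-zero multiple
of $\log|\tilde P_j|_i$. This completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{T:A}, \ref{T:B} and \ref{T:C}}
\label{S:proofs}

\begin{proof}[Proof of Theorem \ref{T:A}]
By Proposition \ref{P:local}, $L_\fp(\vp,1+\ve)$ is a unit multiple of
$\langle x_\ve,z\rangle$ for the Lubin--Tate arc. Proposition
\ref{P:leading}(a) shows that it vanishes to order at least $r_\fp(\vp)$, with
equality exactly when $h$ is non-degenerate. We have $r_\fp(\vp)\ge r(\vp)$
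because $M\subseteq\Sel(V)$. If $r_\fp(\vp)=r(\vp)$, then $\Sel(V)=M$ and
$\Sel(V')=M'$, and $h=\pm H$ by Theorem \ref{T:compare}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:B}]
(a) Let $P=\sum a_iP_i$ be a generator of $M$ with algebraic coordinates, and
put $Q:=\sum\ov a_iP_i\in M'$. The N\'eron--Tate pairing is positive
definite, so $(P,Q)_\infty>0$. Hence $H(P,Q)\ne0$ by Proposition
\ref{P:nonvanish}.

(b) If $L(\vp,1)\ne0$, then $L_\fp(\vp,1)\ne0$ by \eqref{E:interpolate}, and
$r(\vp)=0$ by Theorem \ref{T:A}. Suppose that $L(\vp,s)$ has a simple zero.
The theta series of $\vp$ is a newform of weight two with trivial character.
Let $J/\bQ$ be the associated abelian variety. By the theorems of Gross and
Zagier and of Kolyvagin and Logachev \cite{GZ,KL}, $J(\bQ)$ has rank one over
the Hecke algebra, and $\sha(J/\bQ)$ is finite. The representation induced
from $V$ is a Hecke eigenspace in $V_pJ\otimes L$. So by Shapiro's lemma,
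$\Sel(V)$ is a line, spanned by a class that comes from $J(K)\otimes L$. By
Faltings's theorem, the projection of $V_pJ\otimes L$ onto $V$, followed by
the inclusion of $V$ in $V_pA\otimes L$, is induced by an element of
$\Hom_K(J,A)\otimes L$. Hence $r(\vp)=r_\fp(\vp)=1$. Now apply (a) and Theorem
\ref{T:A}.
\end{proof}

For the rest of the paper we work in the good case. The representations
induced from $V$ and from $V'$ are both $V_pE\otimes_{\bQ_p}L$. Shapiro's
lemma therefore identifies their cohomology over $K$, or over $F$, with that
of $V_pE\otimes L$ over $\bQ$, or over $\bQ_p$. This identification respects
the duality pairings, and it matches the Kummer class of $P\in E(\bQ)$ with
those of $P_+$ and $P_-$.

Let $x^\omega\in H^1_f(F,V)$ be the Kummer class of a non-zero point
$y\in\hat E(p\cO)$, divided by $\log_\omega y$. Then
$\langle x^\omega,\cdot\rangle=\pm\exp^*_\omega$, where $\exp^*_\omega$ is the
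coefficient of $\omega$ in $\exp^*$. The $p$-completion of $E(F)$ is
$\hat E(p\cO)$, which $\log_\omega$ maps isomorphically onto $p\cO$. So
$p\,x^\omega$ generates $H^1_f(F,T)$.

Let $\bQ_\infty=\bigcup\bQ_m$ be the cyclotomic $\bZ_p$-extension. Let
$z^{\mathrm{Kato}}=(z_m^{\mathrm{Kato}})$ be Kato's class in the Iwasawa
cohomology of $V_pE$ \cite[Theorem 12.5]{K2}, normalised so that
\begin{equation}\label{E:katoclass}
\sum_{\sigma\in\Gal(\bQ_m/\bQ)}\eta(\sigma)\,
\sigma\bigl(\exp_\omega^*z_m^{\mathrm{Kato}}\bigr)
=\frac{L_{\{p\}}(E,\eta,1)}{\Omega_E}
\end{equation}
for all characters $\eta$ of $\Gal(\bQ_m/\bQ)$.

\begin{lemma}\label{L:normal}
(a) For all $u\in U$ we have
$\Omega_\pi\cL_u(0)=\pm\langle x^\omega,u\rangle$.

(b) The image of $z_E$ in cyclotomic Iwasawa cohomology is
$\pm z^{\mathrm{Kato}}$.
\end{lemma}

\begin{proof}
(a) Since $\pi=-p$ and $q=p^2$, the constant $c_1$ of Lemma \ref{L:moments} is
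$\pi^{-1}$. By \eqref{E:kato} with $m=k=1$, the number $\pi^{-1}D_1(u)$ is, up
to sign, the trace from $K_1\otimes F$ to $F$ of the dual exponential of $u$
at level one. This trace is $\pm\langle x^\omega,u\rangle$.

(b) (Cf. \cite[\S15.16]{K2}.) By \eqref{E:kato}, the dual exponential of $e$
at level $m$ is $\pm\pi^{-m}(\partial\log\Theta)(\xi_m)\,\omega$. Apply
\eqref{E:eis} with $k=1$ and $\chi=\eta^{-1}$, and use \eqref{E:normal}. We
find that the image of $z_E$ satisfies \eqref{E:katoclass}, up to one overall
sign. The cyclotomic Iwasawa cohomology of $V_pE$ is free of rank one
\cite[Theorem 12.4]{K2}, and $L(E,\eta,1)\ne0$ for infinitely many $\eta$
\cite{Ro2}. Hence \eqref{E:katoclass} determines the class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:C}]
Complex conjugation acts semilinearly on the $\cO$-modules
$E(K)\otimes\bZ_p$ and $\sha(E/K)[p^\infty]$. Since $\cO/\bZ_p$ is unramified
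and $p$ is odd, Galois descent gives
\[
E(K)\otimes\bZ_p=E(\bQ)\otimes\cO,\qquad
\sha(E/K)[p^\infty]=\sha(E/\bQ)[p^\infty]\otimes\cO .
\]
In particular $r(\psi)=r$.

(a) If $\sha(E/\bQ)[p^\infty]$ is infinite, then $r_\fp>r$, and we put
$\fS:=0$. If it is finite, then a basis of $E(\bQ)$ modulo torsion gives
$\cO$-bases of the compact Selmer groups of $T$ and $T'$. Let $\gamma$ be the
constant of Proposition \ref{P:leading}(a) for these bases and for
$x_0=x^\omega$, with $z$ replaced by its unit multiple $z_E$. Define $\fS$ by
$\gamma=(1+1/p)\,\fS$. Proposition \ref{P:leading}(c), applied to
$p\,x^\omega$, shows that $p\gamma$ is a unit multiple of
$\#\sha(E/\bQ)[p^\infty]$. Hence so is $\fS$.

(b) In either case, every arc with $x_0=x^\omega$ satisfies
\begin{equation}\label{E:master}
\langle x_\ve,z_E\rangle
=\Bigl(1+\frac1p\Bigr)\cdot\fS\cdot\det\bigl(h|_{E(\bQ)}\bigr)\cdot\ve^r
+O(\ve^{r+1}).
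\end{equation}
Scale the Lubin--Tate arc so that $x_0=x^\omega$. By Proposition
\ref{P:local} and Lemma \ref{L:normal}(a), we have
\begin{equation}\label{E:LT}
L_p(E,1+\ve)=\pm(1+O(\ve))\,\langle x_\ve,z_E\rangle .
\end{equation}
The first formula now follows from \eqref{E:master} and Theorem
\ref{T:compare}.

For the second formula, take $\alpha\in L$ and let $\lambda_1$ be the
logarithm of the cyclotomic character. Perrin-Riou's big exponential map,
applied to the Frobenius eigenvector attached to $\alpha$, gives a class
$x^\alpha_\ve\in N\otimes R$. By \cite[Theorems 16.4 and 16.6]{K2} it may be
normalised so that
\[
\langle x^\alpha_\ve,z^{\mathrm{Kato}}\rangle=L_\alpha(E,1+\ve),\qquad
x_0^\alpha=\pm\frac{1-1/\alpha}{1+1/\alpha}\,x^\omega .
\]
This class comes from the rank one $(\vp,\Gamma)$-submodule determined by the
eigenvector. So the pairing $h$ of the arc $(\lambda_1,x_\ve^\alpha)$ is the
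height defined by the Selmer complex of that submodule. By Benois's comparison
theorem \cite{Ben}, it is, up to sign, the cyclotomic height defined by the
corresponding splitting of the Hodge filtration. Its determinant on $E(\bQ)$
is therefore $\pm\Reg_\alpha(E)$. Since $1+1/p=(1-1/\alpha)(1+1/\alpha)$, the
second formula follows from \eqref{E:master} and Lemma \ref{L:normal}(b).

(c) Here $E(\bQ)$ has rank one and $\sha(E/\bQ)$ is finite. So $H(P,P)\ne0$ by
Theorem \ref{T:B}(a). Perrin-Riou's conjecture \cite{PR3} at good
supersingular primes follows from Kobayashi's $p$-adic Gross--Zagier formula
\cite{Ko} (see the appendix to \cite{BKO}). It states that in
$H^1_f(\bQ,V_pE)=E(\bQ)\otimes\bQ_p$ we have
\[
z_0^{\mathrm{Kato}}=\pm\Bigl(1+\frac1p\Bigr)
\frac{L'(E,1)}{\Omega_E\,\hat h(P)}\cdot\log_\omega(P)\cdot P .
\]
On the other hand, $\loc_\fp P=\log_\omega(P)\,x^\omega$. So \eqref{E:LT},
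Proposition \ref{P:leading}(b) and Lemma \ref{L:normal}(b) give
\[
\log_\omega(P)\cdot L_p'(E,1)=\pm\,h(P,z_0^{\mathrm{Kato}}),
\]
where $h$ is attached to the Lubin--Tate arc. We substitute the formula for
$z_0^{\mathrm{Kato}}$, apply Theorem \ref{T:compare}, and divide by
$\log_\omega(P)\,H(P,P)$. This gives the stated identity.
\end{proof}

\end{document}
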